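# How fast can a Navier–Stokes flow decay?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all possible time decay laws of unforced Navier–Stokes flows, and we show that their spatial decay can be of arbitrarily high order. Every small solution in a standard critical space is shadowed by a linear flow, with an error that is a superlinear power of its own norm, and conversely. In $\dot H^{1/2}$ this holds uniformly in the Coriolis parameter. An analogous statement holds for large weak solutions in arbitrary domains. It classifies the energy decay laws in $\mathbb R^2$ and $\mathbb R^3$ and yields exponentially decaying flows in $\mathbb R^3$. Finally, for every $N$ we construct a nonzero smooth unforced flow in $\mathbb R^3$ that is $O(|x|^{-N})$ uniformly in time. The best previously known exponent was $N=8$.

## 1. Introduction

We study
$$\partial_tu-\Delta u+\Omega\, e_3\times u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0, \tag{1}$$
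with $\Omega=0$ unless stated otherwise. We write $S(t)$ for the semigroup of the linear equation and $\mathbb P$ for the Leray projector.

### Previous results

**Decay in time.** Ikeda, Kosloff, Niche and Planas [15] proved
$$\|u(t)\|_{\dot H^{1/2}}^2\le C(1+t)^{-\min\{3/2+q^*,\,1\}}$$
for small data, when $\Omega=0$ or $|\Omega|$ is large. Here $q^*$ is the decay character of $(-\Delta)^{1/4}u_0$. Recent algebraic rates for rotating flows are in [11, 25].

This theory compares $u(t)$ with $S(t)u_0$. In $L^2(\mathbb R^3)$ the comparison characterizes the rates $t^{-\alpha}$ with $\alpha<5/4$, by work of Schonbek, Wiegner, Skalák and Brandolese [20, 24, 22, 4]. It was recently extended to a class of slow non-algebraic rates [6]. It breaks down at $t^{-5/4}$, because the nonlinearity generates low frequencies [21, 19].

Faster algebraic decay is known for symmetric flows [3] and on the invariant manifolds of Gallay and Wayne [13]. The classical exponentially decaying planar flows have radial vorticity, so they solve the heat equation, and they have no three-dimensional analogue (see [5]). A description of all decay rates was available for discrete spectrum, by Foias and Saut [10] and Ghisi, Gobbino and Haraux [14].

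**Decay in space.** Dobrokhotov and Shafarevich [9] discovered that localized flows in $\mathbb R^3$ generally develop a tail $|x|^{-4}$ instantly. Brandolese [3] reached $|x|^{-8}$ using icosahedral symmetry. In May 2026, Brandolese and Pageard [5] obtained arbitrary algebraic decay by adding an external force. For the unforced equation they record: "No example of 3D flow decaying faster than $|x|^{-8}$ is known so far."

### New results

All velocity fields are real and divergence free.

**Theorem 1 (critical spaces).** Let $X=\dot H^{1/2}(\mathbb R^3)$ and $\Omega\in\mathbb R$. Alternatively, let $\Omega=0$ and let $X$ be $L^3$, $BMO^{-1}$, or $\dot B^{-1+3/p}_{p,q}$ with $3<p<\infty$, $1\le q\le\infty$. For each $\theta\in(1,2)$ there is $\varepsilon>0$, independent of $\Omega$, such that:

1. If $\|u_0\|_X\le\varepsilon$ and $u$ is the small global mild solution with datum $u_0$, there is $a\in X$ with
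$$\|u(t)-S(t)a\|_X\le\|u(t)\|_X^\theta\quad\text{for all }t\ge0.$$
2. If $\|a\|_X\le\varepsilon$, there is a global mild solution $u$ with
$$\|u(t)-S(t)a\|_X\le\|S(t)a\|_X^\theta\quad\text{for all }t\ge0.$$

No decay character is assumed, and the rates are not capped. After a time shift, part 1 also covers large global solutions in $C([0,\infty);X)$ for $X=\dot H^{1/2}$ or $L^3$ and $\Omega=0$, since these tend to zero [12].

Now let $D\subset\mathbb R^d$, $d=2,3$, be any domain, and let $A$ be its Stokes operator with no-slip condition. A *turbulent solution* is a Leray–Hopf weak solution that satisfies the energy inequality from almost every initial time.

**Theorem 2 (large data, arbitrary domains).** Let $1<\theta<2$.

1. For every turbulent solution $u$ there is $a\in L^2_\sigma(D)$ with
$$\|u(t)-e^{-tA}a\|_2=O(\|u(t)\|_2^\theta)\qquad(t\to\infty).$$
2. For every nonzero $a\in L^2_\sigma(D)$, some strong solution on an interval $[T,\infty)$ satisfies this estimate. If the spectral measure of $a$ has no atom at the bottom of its support, some strong solution on $[0,\infty)$ satisfies $\|u(t)-e^{-tA}a\|_2=o(\|e^{-tA}a\|_2)$.

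Call a function *admissible* if it has the form $e^{-\lambda t}g(t)$, where $\lambda\ge0$ and $g>0$ is completely monotone, with $g(t)\to0$ and $\log g(t)=o(t)$. Two functions are *asymptotic* if their ratio tends to $1$.

**Corollary 3 (all energy decay laws).** In any domain, the energy $\|u(t)\|_2^2$ of a turbulent solution that is not eventually zero is asymptotic to a completely monotone function. In $\mathbb R^2$ and $\mathbb R^3$ it is asymptotic to an admissible function. Conversely, if $D$ contains arbitrarily large balls, every admissible function is asymptotic to the energy of a global strong solution.

Thus $t^{-\alpha}$, $e^{-t^\beta}$ and $t^{-\alpha}e^{-\lambda t}$ all occur in $\mathbb R^3$, for $\alpha,\lambda>0$ and $0<\beta<1$, whereas $ce^{-\lambda t}$ never does. To our knowledge these include the first exponentially decaying finite-energy flows in $\mathbb R^3$.

**Theorem 4 (arbitrary spatial decay).** For every $N$ there is a nonzero smooth solution of the unforced Navier–Stokes equations on $\mathbb R^3\times[0,\infty)$ such that
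$$|u(x,t)|\le C\,(1+|x|+\sqrt t)^{-N}.$$

The solution depends on $N$. We do not settle whether a single nonzero flow can remain in the Schwartz class, a question of Dobrokhotov and Shafarevich recorded in [3]. In Theorems 1 and 2, the datum $a$ is built from the whole trajectory and need not be unique.

**Ideas used.** Section 2 combines the Lyapunov–Perron method with an approximate form of logarithmic convexity [1]. Its moving frequency threshold is related to Fourier splitting [20]. Section 4 is independent of Sections 2 and 3. It uses self-similar variables as in [13], and subtracts moments of the stress as in [5]. We then cancel those moments with freely evolving wave packets instead of a force. Generating stresses by oscillations is an idea from convex integration [8].

## 2. Shadowing without a spectral gap

Let $S(t)$, $t\ge0$, be a semigroup of linear contractions on a Banach space $X$, with $\sup_{t>0}\|S(t)x\|=\|x\|$ for all $x$. We make two assumptions.

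**(S)** For each $\kappa>1$ there is $M\ge1$ with the following property. For every $\lambda>0$ there are bounded operators $L_\lambda(t)$, $t\in\mathbb R$, such that
$$S(s)L_\lambda(t)=L_\lambda(t)S(s)=L_\lambda(t+s)\qquad(s\ge0),$$
$$\|S(t)-L_\lambda(t)\|\le Me^{-\lambda t},\qquad \|L_\lambda(-t)\|\le Me^{\kappa\lambda t}\qquad(t\ge0).$$

**(N)** On a ball $B$ centered at $0$ there are maps $\Phi_t=S(t)+R_t$, $t\ge0$, with $R_0=0$, $R_t(0)=0$ and
$$\|R_t(x)-R_t(y)\|\le K(\|x\|+\|y\|)\|x-y\|.$$
Moreover, $\Phi_{t+s}x=\Phi_t\Phi_sx$ whenever $x,\Phi_sx\in B$.

**Theorem 5.** Under (S) and (N), both conclusions of Theorem 1 hold for the trajectories $u(t)=\Phi_tu_0$. The number $\varepsilon$ depends only on $\theta$, $B$ and the constants in the assumptions.

Fix $\kappa>1$ with $\kappa^4\theta<2$, and set $\sigma=2\kappa^{-3}-\kappa\theta>0$. Put $L_0=0$ and
$$G_\lambda(t)=\begin{cases}S(t)-L_\lambda(t),&t\ge0,\\-L_\lambda(t),&t<0.\end{cases}$$
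For any function $u$ and any times $0=s_0<s_1<\cdots$, we have
$$u(s_j)=S(s_j)u(0)+\sum_{1\le k\le j}S(s_j-s_k)g_k,\qquad g_k:=u(s_k)-S(s_k-s_{k-1})u(s_{k-1}). \tag{2}$$

**Lemma 6.** Let $\varepsilon$ be small. Suppose that $0<\|u(0)\|\le\varepsilon$ and
$$\|u(t)-S(t-s)u(s)\|\le K\|u(s)\|^2\qquad(0\le s\le t).$$
Then there is a positive, continuous, concave, nondecreasing function $\psi$ on $[0,\infty)$ with
$$e^{-\psi(t)}\le\|u(t)\|\le e^{-\psi(t)/\kappa^3}. \tag{3}$$

*Proof.* The hypotheses give $\|u(t)\|\le2\varepsilon$ and $\|u(t)\|\le2\|u(s)\|$ for $s\le t$. They also give $\|u(t)\|\ge\|u(0)\|/2$ for small $t$.

We claim that for $t_0\le t\le t_1$ and $\mu>0$,
$$\|u(t)\|\le4Me^{-\mu(t-t_0)}\Big(\|u(t_0)\|+e^{\kappa^2\mu(t_1-t_0)}\|u(t_1)\|\Big). \tag{4}$$
Translate so that $[t_0,t_1]=[0,T]$. Choose $\tau\in[0,T]$ at which $e^{\mu t}\|u(t)\|$ is at least half its supremum, and put $\rho=\|u(\tau)\|$. Then
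$$\|u(s)\|\le2\rho e^{-\mu(s-\tau)}\qquad(0\le s\le T). \tag{5}$$
Partition $[0,T]$ by its endpoints and the points of $\tau+\mu^{-1}\mathbb Z$. Let $\lambda=\kappa\mu$. Apply $L_\lambda(\tau-T)$ to (2) at time $T$, and subtract the result from (2) at time $\tau$:
$$u(\tau)=G_\lambda(\tau)u(0)+L_\lambda(\tau-T)u(T)+\sum_kG_\lambda(\tau-s_k)g_k .$$
By (5),
$$\|g_k\|\le C\varepsilon\rho\, e^{\mu(\tau-s_k)}\quad(s_k\le\tau),\qquad \|g_k\|\le C\varepsilon\rho\, e^{-2\mu(s_k-\tau)}\quad(s_k>\tau).$$
Since $1<\kappa<\kappa^2<2$, the sum is bounded by two geometric series with total at most $C\varepsilon\rho\le\rho/2$. Hence
$$\rho\le2M\big(e^{-\kappa\mu\tau}\|u(0)\|+e^{\kappa^2\mu(T-\tau)}\|u(T)\|\big).$$
Together with (5), this proves (4).

If $u(T)=0$, letting $\mu\to\infty$ in (4) gives $u=0$ on $(0,T]$, which is impossible. So $\phi=-\log\|u\|$ is finite, and $\phi\ge\log(1/2\varepsilon)$.

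Let $\ell$ be the chord of $\phi$ over an interval $[t_0,t_1]$. On that interval,
$$\ell(t)\le\kappa^2\big(\phi(t)+\log 8M\big).$$
If $\ell'>0$, this follows from (4) with $\mu=\ell'/\kappa^2$. Otherwise it follows from $\phi(t)\ge\phi(t_0)-\log2$.

The least concave majorant $\psi$ of $\phi$ is the supremum of the chords, so it obeys the same bound. It is positive and concave on a half-line, hence nondecreasing. Redefine $\psi(0)$ as $\psi(0+)$, which is at most $\kappa^2(\phi(0)+\log16M)$. For small $\varepsilon$ we obtain $\phi\le\psi\le\kappa^3\phi$. ∎

*Proof of Theorem 5.* Zero data are trivial. Apply Lemma 6 to $\Phi_tu_0$ for part 1, and to $S(t)a$ for part 2. Put $\psi_k=\psi(0)+k$, and let $t_k$ be the first time at which $\psi=\psi_k$, for those $k\ge0$ for which it exists. For each $t$ there is a last $t_j\le t$, and $\psi(t)\le\psi_j+1$.

For $k\ge1$ choose the threshold $\lambda_k=\theta\psi'(t_k+)$. Concavity gives
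$$\lambda_k(t-t_k)\ge\theta(\psi(t)-\psi_k)\qquad\text{for all }t\ge0.$$
By (S), both for $t\ge t_k$ and for $t<t_k$,
$$\|G_{\lambda_k}(t-t_k)\|\le Me^{\kappa\theta\psi_k-\theta\psi(t)}.$$
Since $e^{-\psi(0)}\le\varepsilon$, summation gives the key estimate
$$\sum_{k\ge1}\|G_{\lambda_k}(t-t_k)\|\,e^{-2\psi_{k-1}/\kappa^3}\le C\varepsilon^\sigma e^{-\theta\psi(t)}. \tag{6}$$

*Part 1.* Use (2) with $s_k=t_k$. By (3), $\|g_k\|\le Ke^{-2\psi_{k-1}/\kappa^3}$. Define
$$a=u_0+\sum_{k\ge1}L_{\lambda_k}(-t_k)g_k.$$
The series converges by (6) at $t=0$. By (2),
$$u(t_j)-S(t_j)a=\sum_{k\ge1}G_{\lambda_k}(t_j-t_k)g_k.$$
For arbitrary $t$, take the last $t_j\le t$. Then, for small $\varepsilon$,
$$\|u(t)-S(t)a\|\le\|u(t_j)-S(t_j)a\|+K\|u(t_j)\|^2\le C\varepsilon^\sigma e^{-\theta\psi(t)}\le e^{-\theta\psi(t)}. \tag{7}$$
The conclusion follows from (3).

*Part 2.* On sequences $w=(w_j)$ with $\|w\|_*:=\sup_je^{\theta\psi_j}\|w_j\|\le1$, define
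$$(\mathcal Tw)_j=\sum_{k\ge1}G_{\lambda_k}(t_j-t_k)\,R_{t_k-t_{k-1}}\big(S(t_{k-1})a+w_{k-1}\big).$$
We have $\|S(t_k)a+w_k\|\le2e^{-\psi_k/\kappa^3}$ and $\|w_k-w_k'\|\le e^{-\psi_k/\kappa^3}\|w-w'\|_*$. By (N) and (6), both $\|\mathcal Tw\|_*$ and the Lipschitz constant of $\mathcal T$ are at most $C\varepsilon^\sigma$. Let $w$ be the fixed point.

The operator
$$G_{\lambda_k}(t_j-t_k)-S(t_j-t_{j-1})G_{\lambda_k}(t_{j-1}-t_k)$$
is the identity if $k=j$ and is zero otherwise. Therefore $x_j=S(t_j)a+w_j$ satisfies $x_j=\Phi_{t_j-t_{j-1}}x_{j-1}$. The trajectory $u(t)=\Phi_tx_0$ then satisfies (7), and we conclude by (3). ∎

## 3. Decay in time

### Verification of (S)

In the Hilbert settings, $S(t)=e^{-tA}e^{-t\Omega\mathcal C}$. Here $A\ge0$ is self-adjoint, and $\mathcal C=\mathbb P(e_3\times\cdot)$, present only on $\mathbb R^3$, is a bounded skew-adjoint Fourier multiplier. Take
$$L_\lambda(t)=\mathbf 1_{[0,\lambda]}(A)e^{-tA}e^{-t\Omega\mathcal C},\qquad M=1.$$

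On the other spaces, convolution with a Schwartz kernel has norm at most the $L^1$ norm of the kernel. We use the Carleson norm on $BMO^{-1}$. Fatou's lemma gives $\sup_{t>0}\|S(t)x\|=\|x\|$.

Let $L_\lambda(t)$ have symbol $\chi(|\xi|^2/\lambda)e^{-t|\xi|^2}$, where $\chi$ is smooth, equals $1$ on $[0,\kappa^{1/3}]$, and vanishes beyond $\kappa^{2/3}$. By scaling, assume $\lambda=1$. The $L^1$ norm of a kernel is controlled by the $H^2$ norm of its symbol. Hence
$$\|L_1(-t)\|\le C(1+t)^2e^{\kappa^{2/3}t}\quad(t\ge0),\qquad \|S(t)-L_1(t)\|\le Ct^2e^{-\kappa^{1/3}t}\quad(t\ge1).$$
Also $L_1(t)$ is uniformly bounded on $[0,1]$. This proves (S).

### Verification of (N) and proof of Theorem 1

Let $\mathcal B(u,v)(t)=\int_0^tS(t-s)\mathbb P(u\cdot\nabla v)\,ds$. By the contraction principle, (N) holds if some path space $E$ satisfies
$$\|S(\cdot)x\|_E\le C\|x\|_X,\qquad \|u(\cdot+s)\|_E\le C\|u\|_E,$$
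$$\|\mathcal B(u,v)\|_E+\sup_t\|\mathcal B(u,v)(t)\|_X\le C\|u\|_E\|v\|_E .$$
The semiflow identity follows from uniqueness in a small ball of $E$. We recall why these estimates hold.

*Hilbert spaces.* Take $X=\dot H^{1/2}(\mathbb R^3)$, or $X=\operatorname{Dom}(A^{1/4})$ on a three-dimensional domain, or $X=L^2_\sigma$ on a planar domain. Set
$$\|u\|_E=\|u\|_{L^\infty_tX}+\|A^{1/2}u\|_{L^2_tX}.$$
With $f=\mathbb P(u\cdot\nabla v)$, the energy estimate gives $\|\mathcal B(u,v)\|_E\le C\|A^{-1/2}f\|_{L^2_tX}$, uniformly in $\Omega$.

In any three-dimensional domain, $\|x\|_6\le C\|A^{1/2}x\|_2$, and by interpolation $\|x\|_3\le C\|A^{1/4}x\|_2$. Duality gives
$$\|A^{-1/4}f\|_2\le C\|A^{1/2}u\|_2\|A^{1/2}v\|_2,\qquad \|A^{-1/2}f\|_2\le C\|A^{1/4}u\|_2\|A^{1/2}v\|_2.$$
We conclude using $\|A^{1/2}u\|_2^2\le\|A^{1/4}u\|_2\|A^{3/4}u\|_2$. In two dimensions, use $\|A^{-1/2}f\|_2\le\|u\|_4\|v\|_4$ and Ladyzhenskaya's inequality.

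*$L^3$ and Besov spaces.* Use Kato's norm $\sup_tt^{(1-3/p)/2}\|u(t)\|_p$, with $p=6$ for $L^3$. The linear and bilinear estimates in $E$ are classical [16, 2]. The bound in $L^3$ follows from $\int_0^t(t-s)^{-1/2}s^{-1/2}ds=\pi$.

For Besov spaces, write $\mathcal B=\mathbb P\operatorname{div}F$ with $F(t)=\int_0^te^{(t-s)\Delta}(u\otimes v)\,ds$. For $u,v$ of unit norm, $\|F(t)\|_p\le Ct^{3/(2p)}$. Combined with the bound in $E$, this gives
$$\|\dot\Delta_j\mathcal B(t)\|_p\le Ct^{3/(2p)}\min(2^j,t^{-1/2}),$$
and hence a uniform bound in $\dot B^{-1+3/p}_{p,1}$.

*$BMO^{-1}$.* Koch and Tataru [17] prove the linear and bilinear estimates for
$$\|u\|_E=\sup_t\sqrt t\,\|u(t)\|_\infty+\sup_{x,R}\Big(R^{-3}\int_0^{R^2}\!\!\int_{B(x,R)}|u|^2\Big)^{1/2}.$$
To bound a time shift by $s$, use the first term when $R^2\le s$ and the second otherwise. Splitting the integral defining $F$ at $t/2$ likewise gives $\|F(t)\|_\infty\le C\|u\|_E\|v\|_E$. Finally, $\mathbb P\operatorname{div}$ maps $L^\infty$ to $BMO^{-1}$.

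Theorem 1 now follows from Theorem 5. ∎

### Proof of Theorem 2

We use two classical facts, valid in every domain [18, 23]. Turbulent solutions tend to zero in $L^2$. A weak solution satisfying the energy inequality coincides with any weak solution with the same datum in Serrin's class $L^4_tL^6_x$ ($L^4_tL^4_x$ if $d=2$).

Take $X=\operatorname{Dom}(A^{1/4})$ if $d=3$, and $X=L^2_\sigma$ if $d=2$. Since $\nabla u\in L^2_tL^2_x$, there is a time $T$ from which the energy inequality holds and at which $\|u(T)\|_X\le\varepsilon$. Then $u(T+t)=\Phi_tu(T)$. If $u(T)=0$, take $a=0$. Otherwise Theorem 5 gives $v(t)=e^{-(t-T)A}b$, with $b\ne0$, such that
$$\|u(t)-v(t)\|_X\le C\|v(t)\|_X^\theta\qquad(t\ge T).$$

Choose $\Lambda>0$ with $\mathbf 1_{[0,\Lambda]}(A)b\ne0$. Then $\|v(t)\|_2\ge ce^{-\Lambda t}$, so
$$\|\mathbf 1_{(2\Lambda,\infty)}(A)v(t)\|_X\le Ce^{-2\Lambda t}\le C\|v(t)\|_2^2 .$$
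It follows that $\|v\|_X\le C\|v\|_2$, and therefore $\|u-v\|_2\le C\|v\|_2^\theta$. As $A$ is injective, $\|v\|_2\to0$, so $\|u\|_2/\|v\|_2\to1$. Part 1 holds with $a=e^{TA}\mathbf 1_{[0,2\Lambda]}(A)b$.

For part 2, apply the converse in Theorem 5 to $b=e^{-TA}a$, which is small in $X$ for large $T$. Pass to $L^2$ norms as above.

Finally, suppose that the bottom $\lambda_0$ of the spectral support of $a$ is not an atom. Then $a_\delta=\mathbf 1_{[\lambda_0,\lambda_0+\delta]}(A)a$ is small in $X$ for small $\delta$. Moreover,
$$\|e^{-tA}(a-a_\delta)\|_2\le Ce^{-(\lambda_0+\delta)t},\qquad \|e^{-tA}a_\delta\|_2\ge ce^{-(\lambda_0+\delta/2)t}.$$
So we may use $b=a_\delta$ and $T=0$. ∎

### Proof of Corollary 3

By Theorem 2, the energy is asymptotic to $\int e^{-st}d\nu_a(s)$, where $\nu_a\neq0$ is the spectral measure of $a$ for $2A$. This function is completely monotone. In $\mathbb R^d$ the measure has no atoms. Factoring out $e^{-\lambda t}$, with $\lambda=\min\operatorname{supp}\nu_a$, shows that the function is admissible.

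Conversely, if $D$ contains arbitrarily large balls, then $A$ has spectrum $[0,\infty)$: curls of slowly cut off plane waves form Weyl sequences. Let $e^{-\lambda t}g(t)$ be admissible. By Bernstein's theorem,
$$g(t)=\int_{(0,1]}e^{-st}d\nu(s)+O(e^{-t})\qquad(t\ge1),$$
where $\nu$ is finite and positive and $0\in\operatorname{supp}\nu$. For $n\ge0$, partition $(2^{-n-1},2^{-n}]$ into finitely many intervals $I$ of length at most
$$\eta_n=2^{-n}\inf_{t\ge1}t^{-2}g(t)e^{2^{-n-1}t}>0.$$
Choose $a_I$ in the range of $\mathbf 1_{\lambda+I}(2A)$ with $\|a_I\|_2^2=\nu(I)$, and set $a=\sum_Ia_I$. For $t\ge1$,
$$\big|e^{\lambda t}\|e^{-tA}a\|_2^2-g(t)\big|\le C\sum_n\eta_nte^{-2^{-n-1}t}+Ce^{-t}\le Cg(t)/t.$$
The spectral measure of $a$ has no atom at its bottom, so Theorem 2 supplies the solution. ∎

## 4. Decay in space: proof of Theorem 4

Fix an integer $N\ge4$, and let $m_0$ be a large integer. Constants may depend on $N$ but not on $m_0$, and $o(1)$ refers to $m_0\to\infty$. Normalize the Fourier transform so that $\widehat{fg}=\hat f*\hat g$. Write $r=|\xi|$ and $P(\xi)=I-\xi\otimes\xi/r^2$, and let $B_2=\{r<2\}$.

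### 4.1. A self-similar series

We look for a solution on $t\ge1$ of the form
$$u(x,t)=\sum_{\nu\in\mathbb N,\ \nu\ge m_0^2}t^{-1/2-\nu}\,U_\nu(x/\sqrt t). \tag{8}$$
For two sequences of profiles, let $W_\mu(U,V)$ be the traceless symmetric part of $\sum_{\nu+\nu'=\mu}U_\nu\otimes V_{\nu'}$. Since $\mathbb P$ annihilates gradients, the equations for the profiles are
$$\mathcal L_\nu\hat U_\nu=-iP(\xi)\hat W_\nu(U,U)\,\xi,\qquad \mathcal L_\nu=\tfrac r2\partial_r+r^2+1-\nu. \tag{9}$$
Spatial spreading comes from the singularity of $P$ at $0$. We remove it by making the moments of every $W_\mu$ vanish.

Let $\mathcal P$ be the space of polynomials of degree less than $N$ with values in real traceless symmetric matrices. Define $\mathcal M_\mu(U,V)\in\mathcal P^*$ by
$$\mathcal M_\mu(U,V)(h)=\int W_\mu(U,V):h\,dy .$$
It vanishes exactly when $T\hat W_\mu$, the Taylor polynomial of degree $N-1$ at $0$, vanishes.

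Put $I_m=\mathbb N\cap[m^2,(m+1)^2)$ and $d_\nu(\xi)=1+|r-\sqrt\nu|$. Let $\mathcal X$ be the Banach space of sequences $(U_\nu)_{\nu\ge m_0^2}$ of real divergence-free fields with finite norm
$$\|U\|=\sup_{m\ge m_0,\ R\ge1}\ m^2R^2\sum_{\nu\in I_m}\ \sum_{|\alpha|\le N}\int_{\{d_\nu\ge R\}}|\partial^\alpha\hat U_\nu|\,d\xi .$$
Taking $R=1$ shows that
$$\sum_\nu\ \sup_y\,(1+|y|)^N|U_\nu(y)|\le C\|U\|. \tag{10}$$
Let $\mathcal Y$ be the Banach space of sequences $(z_\mu)_{\mu\ge2m_0^2}$ in $\mathcal P^*$ with finite norm
$$\|z\|=\sup_m\ m^4\sum_{\mu\in I_m}|z_\mu|.$$

### 4.2. The linear equation

Let $f=\mathcal G_\nu F$ be the solution of $\mathcal L_\nu f=F$ along each ray, with $f=0$ at $r=\sqrt\nu$. This operator preserves the conditions $\xi\cdot F=0$ and $F(-\xi)=\overline{F(\xi)}$.

**Lemma 7.** Let $w=w(r)>0$ be locally Lipschitz on $[0,\infty)$, with $|w'|\le5w$. For large $\nu$ and $F\in W^{N,1}_{\rm loc}$,
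$$\sum_{|\alpha|\le N}\int w\,d_\nu\,(r+\sqrt\nu)\,|\partial^\alpha f|\le C\sum_{|\alpha|\le N}\int w\,|\partial^\alpha F|,$$
with $C$ independent of $\nu$ and $w$.

*Proof.* On the shell $\Sigma=\{|r-\sqrt\nu|<20\}$ the equation reads
$$\partial_rf+2r^{-1}(r^2+1-\nu)f=2F/r.$$
The coefficient and its derivatives are bounded there uniformly in $\nu$. The coordinates $(r,\sqrt\nu\,\xi/r)$ are uniformly smooth at unit scale. Integrating and differentiating this ordinary differential equation gives
$$\|f\|_{W^{N,1}(\Sigma)}\le C\nu^{-1/2}\|F\|_{W^{N,1}(\Sigma)}. \tag{11}$$
Since $w$ is comparable to a constant on $\Sigma$, this is the required estimate there.

Let $\beta$ be a fixed smooth function of $r-\sqrt\nu$ that vanishes for $|r-\sqrt\nu|\le10$ and equals $1$ off $\Sigma$. Then $g=\partial^\alpha(\beta f)$ satisfies
$$\tfrac r2\partial_rg+\big(r^2-\nu+1+\tfrac{|\alpha|}2\big)g=H:=\partial^\alpha\big(\beta F+\tfrac r2\beta'f\big).$$
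Multiply by $w\operatorname{sgn}(r-\sqrt\nu)\,\bar g/|g|$, take real parts, and integrate by parts over an annulus $r_1<r<r_2$ containing $\Sigma$. Both boundary terms are nonnegative. Hence, on this annulus,
$$\int w\,|g|\,\big(|r^2-\nu|-\tfrac52r-N\big)\le\int w|H|.$$
On the support of $g$ the bracket is at least $c\,d_\nu(r+\sqrt\nu)$, provided $\sqrt\nu\ge N$. The part of $H$ containing $f$ is controlled by (11). Now let $r_1\to0$ and $r_2\to\infty$.

A point is removable for $W^{N,1}$ in $\mathbb R^3$. Thus the estimate and the equation hold distributionally across the origin. ∎

### 4.3. Bilinear estimates

Fix a radial $\chi\in C_c^\infty(B_2)$ equal to $1$ near $0$. With $W_\mu=W_\mu(U,V)$, define
$$F_\mu=-iP(\xi)\big(\hat W_\mu-\chi\,T\hat W_\mu\big)\xi,\qquad \widehat{\mathcal Q(U,V)_\mu}=\mathcal G_\mu F_\mu .$$

**Lemma 8.** The symmetric bilinear maps $\mathcal Q:\mathcal X\times\mathcal X\to\mathcal X$ and $\mathcal M:\mathcal X\times\mathcal X\to\mathcal Y$ are bounded uniformly in $m_0$.

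*Proof.* Let $\|U\|=\|V\|=1$. If $\nu\in I_i$, $\nu'\in I_j$ and $\mu=\nu+\nu'\in I_m$, then
$$\big|\sqrt{i^2+j^2}-m\big|\le4. \tag{12}$$
By symmetry assume $i\le j$, so that $j\ge m/2$. For fixed $m$, each value of $i$ occurs in boundedly many pairs satisfying (12), and so does each value of $j-i$. Treating $i\le j/2$ and $i>j/2$ separately, we obtain
$$\sum_{(i,j)\text{ satisfying (12)}}i^{-2}j^{-2}(1+|i-j|)^{-2}\le Cm^{-4}. \tag{13}$$

Let $\xi,\eta$ be the frequencies of the two factors. The triangle inequality gives
$$d_\mu(\xi+\eta)\le d_\nu(\xi)+d_{\nu'}(\eta)+4i.$$
If $d_\mu(\xi+\eta)\ge R$ and $i\le R/12$, then $d_\nu(\xi)$ or $d_{\nu'}(\eta)$ is at least $R/3$. Such a pair of blocks contributes at most $Ci^{-2}m^{-2}R^{-2}$ to the sum below. A pair with $i>R/12$ contributes at most $Ci^{-2}m^{-2}$. Summing over the pairs,
$$\sum_{\mu\in I_m}\ \sum_{|\alpha|\le N}\int_{\{d_\mu\ge R\}}|\partial^\alpha\hat W_\mu|\le Cm^{-2}R^{-1}. \tag{14}$$

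If $|\xi+\eta|\le2$, then $d_\nu(\xi)+d_{\nu'}(\eta)\ge(1+|i-j|)/2$. In a convolution we may put $N$ derivatives on each factor. The embedding $W^{2N,1}(B_2)\subset C^N(\overline{B_2})$ and (13) therefore give
$$\sum_{\mu\in I_m}\|\hat W_\mu\|_{C^N(\overline{B_2})}\le Cm^{-4}. \tag{15}$$
This bounds $\mathcal M$.

To bound $\mathcal Q$, apply Lemma 7 with
$$w=\frac{\min(1,d_\mu/R)^3}{d_\mu\,(r+\sqrt\mu)}.$$
The left side of the lemma then dominates the tail over $\{d_\mu\ge R\}$ in the norm of $\mathcal X$.

Outside $B_2$, the derivatives of $F_\mu$ of order at most $N$ are bounded by $Cr\sum_{|\alpha|\le N}|\partial^\alpha\hat W_\mu|$. Decompose dyadically in $d_\mu$ and use (14). The contribution of this region, summed over $\mu\in I_m$, is at most
$$Cm^{-2}\sum_{k\ge0}\min(1,2^k/R)^3\,2^{-2k}\le Cm^{-2}R^{-2}.$$
On $B_2$, Taylor's theorem and the homogeneity of $P$ give $\|F_\mu\|_{W^{N,\infty}}\le C\|\hat W_\mu\|_{C^N}$. Also $w\le CR^{-2}$ there. By (15), this region contributes at most $Cm^{-4}R^{-2}$. ∎

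### 4.4. Controlling the moments with free waves

Call $U\in\mathcal X$ *free* if $\mathcal L_\nu\hat U_\nu=0$ for all $\nu$. We now construct a free sequence whose moments are almost zero and at which the moment map is a submersion. The moment of index $\mu$ is corrected by two waves with indices close to $\mu/2$. Their frequencies overlap, so the correction loses nothing in our norms.

**Lemma 9.** There are a free $Z\in\mathcal X$ and a linear map $J:\mathcal Y\to\mathcal X$ with free values such that $0<c\le\|Z\|\le C$, $\|J\|\le C$, and
$$\|\mathcal M(Z,Z)\|=o(1),\qquad \|2\mathcal M(Z,Jz)-z\|\le o(1)\|z\|.$$

*Proof.* **Step 1: packets.** Let $\omega,\mathbf e$ be orthogonal unit vectors, and let $q$ be a real polynomial of degree less than $N$ on $\omega^\perp$. A subscript $\perp$ denotes projection onto $\omega^\perp$. Put $b_q(\zeta)=q(i\nabla_\zeta)e^{-2|\zeta|^2}$ on $\omega^\perp$. Fix a smooth $\vartheta$ that vanishes below $1/2$ and equals $1$ near $1$. Define
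$$\varphi(\xi)=\Big(\frac r{\sqrt\nu}\Big)^{2\nu-2}e^{\nu-r^2}\ b_q\Big(\frac{\sqrt\nu\,\xi_\perp}r\Big)\,\vartheta\Big(\frac{\omega\cdot\xi}r\Big)P(\xi)\mathbf e .$$
The last three factors are homogeneous of degree $0$, so $\mathcal L_\nu\varphi=0$. Let $\Psi[\nu,\omega,\mathbf e,q]$ be the real divergence-free field with Fourier transform $\varphi(\xi)+\overline{\varphi(-\xi)}$.

For large $\nu$ and $|\alpha|\le N$,
$$|\partial^\alpha\varphi(\sqrt\nu\,\omega+\zeta)|\le C|q|(1+|\zeta|)^{-10}. \tag{16}$$
Indeed, for $r\le\sqrt\nu/2$ these derivatives are $O(|q|e^{-c\nu})$. For $r\ge\sqrt\nu/2$, use
$$(r/\sqrt\nu)^{2\nu}e^{\nu-r^2}\le e^{-(r-\sqrt\nu)^2}.$$
Each derivative of the radial factor costs at most $C(1+|r-\sqrt\nu|)$, and the derivatives of $\sqrt\nu\,\xi_\perp/r$ are bounded. On the support, $|\zeta|\le|r-\sqrt\nu|+C|\sqrt\nu\,\xi_\perp/r|$. This proves (16).

As $\nu\to\infty$, Taylor expansion gives
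$$\varphi(\sqrt\nu\,\omega+\zeta)\to e^{-2(\omega\cdot\zeta)^2}b_q(\zeta_\perp)\mathbf e$$
locally in $C^N$. The limit is the Fourier transform of a positive multiple of $q(y_\perp)e^{-|y|^2/8}\mathbf e$.

For two packets define $\langle\Psi,\Psi'\rangle\in\mathcal P^*$ by $h\mapsto\int\Psi\cdot h\Psi'\,dy$. It is given by derivatives at $0$ of $\hat\Psi*\hat\Psi'$. By (16),
$$|\langle\Psi,\Psi'\rangle|\le C|q||q'|(1+\Gamma)^{-10},\qquad \Gamma=\min_\pm\big|\sqrt\nu\,\omega\pm\sqrt{\nu'}\,\omega'\big|. \tag{17}$$
Dominated convergence gives, for some $c_0>0$ and uniformly in $m\ge m_0$ and $\delta\in[0,2]$,
$$\begin{aligned}&\big\langle\Psi[m^2,\omega,\mathbf e,1],\Psi[(m+\delta)^2,\omega,\mathbf e,q]\big\rangle(h)\\&\qquad=c_0\int \mathbf e\cdot h(y)\mathbf e\ q(y_\perp)\,e^{-|y|^2/4}\cos(\delta\,\omega\cdot y)\,dy+o(1)|h||q|.\end{aligned} \tag{18}$$

**Step 2: directions.** There is a finite family of orthonormal pairs $(\omega_l,\mathbf e_l)$ such that:

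- (a) if $h\in\mathcal P$ and $\mathbf e_l\cdot h(y)\mathbf e_l=0$ for all $l$ and all $y\perp\omega_l$, then $h=0$;
- (b) the vectors $\pm\omega_l$ are all distinct;
- (c) $\sum_l\mathbf e_l\otimes\mathbf e_l$ is a multiple of the identity.

The family of all pairs has property (a), because any $y,\mathbf e\in\mathbb R^3$ have a common unit normal. Since $\mathcal P$ is finite dimensional, a finite subfamily suffices. Property (a) survives a small perturbation, which we use to arrange (b). To get (c), complete each $\mathbf e_l$ to an orthonormal basis and give each added vector a new normal direction.

Let $\Lambda_\delta$ map a family $(q_l)$ to the element of $\mathcal P^*$ obtained by summing the main terms in (18) over $l$. We claim that $\Lambda_\delta$ is onto. Suppose that $h\ne0$ annihilates its range. Since $q_l$ is arbitrary, each polynomial
$$y_\perp\longmapsto\int_{\mathbb R}\mathbf e_l\cdot h(y_\perp+s\omega_l)\mathbf e_l\ e^{-s^2/4}\cos(\delta s)\,ds$$
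vanishes. Its homogeneous part of degree $\deg h$ is
$$2\sqrt\pi\,e^{-\delta^2}\,\mathbf e_l\cdot h_{\rm top}(y_\perp)\mathbf e_l,$$
where $h_{\rm top}$ is the leading homogeneous part of $h$. By (a), $h_{\rm top}=0$, a contradiction.

By compactness, the maps $\Lambda_\delta$, $0\le\delta\le2$, have uniformly bounded linear right inverses. The same holds, uniformly, after rotating the whole family.

Choose a unit vector $k$ for which the numbers $|k\cdot\omega_l|$ are distinct and lie in $(0,1)$. Let $O$ be a rotation about $k$ by an irrational multiple of $\pi$. Then the vectors $\pm O^m\omega_l$, $m\in\mathbb Z$, are all distinct.

**Step 3: construction.** For $m\ge m_0$ set
$$Z_{m^2}=m^{-2}\sum_l\Psi[m^2,O^m\omega_l,O^m\mathbf e_l,1],$$
and let the other entries of $Z$ vanish.

Given $z\in\mathcal Y$ and $\mu\ge2m_0^2$, define $m$ by $2m^2\le\mu<2(m+1)^2$. Put $\nu=\mu-m^2$, so that $\delta=\sqrt\nu-m\in[0,2)$. Apply to $z_\mu$ the right inverse of $\Lambda_\delta$ for the family rotated by $O^m$, obtaining polynomials $(q_{\mu,l})$. Place
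$$\tfrac12m^2\sum_l\Psi[\nu,O^m\omega_l,O^m\mathbf e_l,q_{\mu,l}]$$
in the entry of index $\nu$. Let $Jz$ be the sum of these contributions over $\mu$.

Give each of these packets the label $(m,l)$. Packets with first label $m$ have indices in $I_m\cup I_{m+1}$. Their coefficients, including the factor $|q|$, sum to at most $Cm^{-2}$ in $Z$ and to at most $Cm^{-2}\|z\|$ in $Jz$. Thus (16) gives $\|Z\|+\|J\|\le C$.

For distinct labels $(i,l)$ and $(j,l')$, the separation in (17) satisfies $\Gamma\ge|i-j|-2$. If $|i-j|\le L$, the choice of $O$ also gives $\Gamma\ge c_Lm_0$, with $c_L>0$. Consequently $\inf\Gamma\to\infty$ as $m_0\to\infty$. This implies $\|Z\|\ge c$, and also
$$(1+\Gamma)^{-10}\le o(1)(1+|i-j|)^{-2}.$$
Such a pair contributes only to blocks $I_m$ satisfying (12). By (13), pairs with distinct labels contribute $o(1)$ to $\mathcal M(Z,Z)$ and $o(1)\|z\|$ to $\mathcal M(Z,Jz)$, in the norm of $\mathcal Y$.

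It remains to consider equal labels. In $\mathcal M(Z,Z)$ they contribute $o(1)m^{-4}$ at the index $2m^2$, by (18), (c) and $\operatorname{tr}h=0$. In $2\mathcal M_\mu(Z,Jz)$ they contribute $z_\mu$ with an error at most $o(1)|z_\mu|$, by (18) and the choice of $q_{\mu,l}$. ∎

### 4.5. Conclusion

For $\|z\|\le1$ and small $\varepsilon>0$, Lemma 8 and the contraction principle give a solution $V=V(z)\in\mathcal X$ of
$$V=Z+Jz+\varepsilon\,\mathcal Q(V,V).$$
The map $z\mapsto V(z)-Z-Jz$ has size and Lipschitz constant at most $C\varepsilon$. Therefore
$$z-\mathcal M(V,V)=-\mathcal M(Z,Z)+\big(z-2\mathcal M(Z,Jz)\big)-\mathcal M(Jz,Jz)+\mathcal E(z),$$
where $\mathcal E$ also has size and Lipschitz constant at most $C\varepsilon$.

On the ball $\|z\|\le\eta$, Lemmas 8 and 9 bound the right side by $o(1)+C\eta^2+C\varepsilon$, and its Lipschitz constant by $o(1)+C\eta+C\varepsilon$. Choose $\eta$ small, then $m_0\ge N$ large and $\varepsilon$ small. The map $z\mapsto z-\mathcal M(V(z),V(z))$ is then a contraction of this ball. At its fixed point,
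$$\mathcal M(V,V)=0,\qquad \|V\|\ge c-C\eta-C\varepsilon>0.$$

Set $U=\varepsilon V$. Then $U-\mathcal Q(U,U)$ is free, and all the Taylor polynomials $T\hat W_\mu(U,U)$ vanish. Hence $U$ solves the unmodified equations (9).

By (10), the series (8) and the corresponding series for $u\otimes u$ converge absolutely in $L^2\cap L^\infty$, locally uniformly for $t\ge1$. Summing (9) shows that $u\in C([1,\infty);L^2\cap L^\infty)$ solves
$$\partial_tu-\Delta u+\mathbb P\operatorname{div}(u\otimes u)=0$$
in distributions. It is thus a bounded mild solution, and is smooth for $t>1$. Again by (10),
$$|u(x,t)|\le Ct^{-1/2-m_0^2}\,(1+|x|/\sqrt t)^{-N}\le C(\sqrt t+|x|)^{-N}.$$
Finally, $\sqrt t\,u(\sqrt t\,y,t)$ is a power series in $1/t$ whose coefficients $U_\nu(y)$ are not all identically zero. So $u$ does not vanish identically on $t\ge2$. The flow $u(x,t+2)$ proves Theorem 4. ∎

## References

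1. S. Agmon, L. Nirenberg, *Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space*, Comm. Pure Appl. Math. 20 (1967).
2. H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
3. L. Brandolese, *Space-time decay of Navier–Stokes flows invariant under rotations*, Math. Ann. 329 (2004).
4. L. Brandolese, *Characterization of solutions to dissipative systems with sharp algebraic decay*, arXiv:1509.05928. See also [7].
5. L. Brandolese, M. Pageard, *Solutions of the Navier–Stokes equations with forced rapid space-time decay*, arXiv:2605.09744.
6. L. Brandolese, M. Pageard, C. F. Perusato, *Non-algebraic decay for solutions to the Navier–Stokes equations*, arXiv:2512.21312.
7. L. Brandolese, C. F. Perusato, P. R. Zingano, *On the topological size of the class of Leray solutions with algebraic decay*, arXiv:2307.10630.
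8. C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
9. S. Yu. Dobrokhotov, A. I. Shafarevich, *Some integral identities and remarks on the decay at infinity of solutions of the Navier–Stokes equations*, Russian J. Math. Phys. 2 (1994).
10. C. Foias, J.-C. Saut, *Asymptotic behavior, as $t\to+\infty$, of solutions of Navier–Stokes equations and nonlinear spectral manifolds*, Indiana Univ. Math. J. 33 (1984).
11. M. Fujii, Y. Li, J. Xu, *Sharp decay estimates for global solutions to the incompressible rotating Navier–Stokes equations*, arXiv:2607.05237.
12. I. Gallagher, D. Iftimie, F. Planchon, *Asymptotics and stability for global solutions to the Navier–Stokes equations*, Ann. Inst. Fourier 53 (2003).
13. Th. Gallay, C. E. Wayne, *Long-time asymptotics of the Navier–Stokes and vorticity equations on $\mathbb R^3$*, Phil. Trans. R. Soc. A 360 (2002).
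14. M. Ghisi, M. Gobbino, A. Haraux, *A description of all possible decay rates for solutions of some semilinear parabolic equations*, arXiv:1402.5355.
15. M. Ikeda, L. Kosloff, C. J. Niche, G. Planas, *Algebraic decay rates for 3D Navier–Stokes and Navier–Stokes–Coriolis equations in $\dot H^{1/2}$*, arXiv:2206.09445.
16. T. Kato, *Strong $L^p$-solutions of the Navier–Stokes equation in $\mathbb R^m$, with applications to weak solutions*, Math. Z. 187 (1984).
17. H. Koch, D. Tataru, *Well-posedness for the Navier–Stokes equations*, Adv. Math. 157 (2001).
18. K. Masuda, *Weak solutions of Navier–Stokes equations*, Tôhoku Math. J. 36 (1984).
19. T. Miyakawa, M. E. Schonbek, *On optimal decay rates for weak solutions to the Navier–Stokes equations in $\mathbb R^n$*, Math. Bohem. 126 (2001).
20. M. E. Schonbek, *$L^2$ decay for weak solutions of the Navier–Stokes equations*, Arch. Rational Mech. Anal. 88 (1985).
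21. M. E. Schonbek, *Lower bounds of rates of decay for solutions to the Navier–Stokes equations*, J. Amer. Math. Soc. 4 (1991).
22. Z. Skalák, *On the characterization of the Navier–Stokes flows with the power-like energy decay*, J. Math. Fluid Mech. 16 (2014).
23. H. Sohr, *The Navier–Stokes Equations: An Elementary Functional Analytic Approach*, Birkhäuser, 2001.
24. M. Wiegner, *Decay results for weak solutions of the Navier–Stokes equations on $\mathbb R^n$*, J. London Math. Soc. 35 (1987).
25. T. Yoshizawa, *Temporal decay estimates for global solutions of the Navier–Stokes equations with the Coriolis force*, arXiv:2604.21217.
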